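\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bH}{\mathbf H}
\newcommand{\bh}{\mathbf h}
\newcommand{\NN}{\mathcal N}
\newcommand{\MM}{\mathcal M}
\newcommand{\DD}{\mathcal D}
\newcommand{\WW}{\mathcal W}
\newcommand{\XX}{\mathcal X}
\newcommand{\HH}{\mathcal H}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\nab}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\jy}{\langle y\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
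\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\title[Stable blow-up for the skew mean curvature flow]{Stable blow-up for the skew mean curvature flow in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35Q55; Secondary: 35B44, 53E10}
\keywords{Skew mean curvature flow, stable blow-up, neckpinch}

\begin{document}

\begin{abstract}
The skew mean curvature flow moves a $d$ dimensional submanifold of $\R^{d+2}$ by its mean curvature vector turned through a right angle. This quasilinear Schr\"odinger evolution is known to be locally well-posed, and to have global solutions near a plane. We prove that for all sufficiently large $d$, every isotopy class of closed submanifolds contains an open set of smooth data whose solutions become singular in finite time. No symmetry is assumed. All these solutions form a neckpinch with the same profile, and their curvature blows up at the rate $(T-t)^{-1/2}|\log(T-t)|^{1/4}$.
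\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns the formation of singularities for the skew mean curvature flow (SMCF). Much is now known about the local Cauchy problem for this flow, and about small perturbations of a plane. For large data, the basic question is whether solutions break down, and whether breakdown is an accident which a small change of the data would remove. We show that in high dimensions there are singularities which no small perturbation removes, and we describe them.

\subsection{The (SMCF) equations}
Let $F(t):\Sigma\to\R^{d+2}$ be immersions of an oriented $d$ dimensional manifold, with images $\Sigma_t$, second fundamental form $\bh$ and mean curvature vector $\bH$. If $J$ denotes the positive quarter turn in the normal plane, the flow reads
\begin{equation}\label{smcf}
(\pa_tF)^\perp=J\bH .
\end{equation}
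For $d=1$ this is the vortex filament equation, whose smooth closed solutions are global. For $d\ge2$ it models vortex membranes in superfluids and ideal fluids \cite{Je,Sh,Kh}. It is the Hamiltonian flow of the volume \cite{HV}.

Smooth closed data have unique smooth local solutions, by Song--Sun \cite{SS} and Song \cite{So}. Huang and Tataru proved local well-posedness for $\bh\in H^s$, $s>d/2$, first for small data \cite{HT1,HT2} and then for large data \cite{HT3}. For surfaces near a plane the regularity was lowered further in \cite{ZZ,SZZ2}. Global solutions near a plane were obtained by Li \cite{Li} and Huang--Li--Tataru \cite{HLT}, and at critical regularity for $d\geq3$ in \cite{LSZZ,SZZ1}.

\subsection{Scaling and singularities}
Far less is known about breakdown. The closest earlier result is due to Khesin and Yang \cite{KY}. They found that products of round spheres $S^m\times S^l$, $0<m<l$, collapse in finite time, with one radius tending to zero and the other to infinity. These solutions are homogeneous, so that \eqref{smcf} reduces to an ODE. To our knowledge no blow-up solution of \eqref{smcf} was known to be stable.

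For the mean curvature flow, stability of neckpinches is known \cite{GKS,GK,CDS}, but the proofs depend on parabolic smoothing. Stable blow-up is also known for several semilinear Schr\"odinger equations, see for instance \cite{MR,MRS,OA}. The present problem is quasilinear and has no smoothing. In addition, a neck carries a trapped closed geodesic, and a thin cylinder is linearly unstable.

The scaling $F\mapsto\mu^{-1}F(\mu^2t)$ suggests the blow-up rate $|\bh|\sim(T-t)^{-1/2}$. The stable rate which we find is faster by a power of a logarithm.

\subsection{The main result}
Set $k=d-1$ and write $\R^{d+2}=\R^k_x\times\R_z\times\C$. By a \emph{tube} we mean a submanifold of the form
\begin{equation}\label{tube}
(x,\theta)\mapsto\big(x,\ z(x,\theta),\ R(x,\theta)e^{i\theta}\big),\qquad R>0 .
\end{equation}

\begin{thm}[Stable neckpinch]\label{main}
There is $d_0$ such that the following holds for $d\ge d_0$, with a constant $c_d=2/d+O(d^{-2})$. Let $\Sigma\subset\R^{d+2}$ be a closed oriented embedded $d$ dimensional submanifold, and let $B$ be an open ball which meets $\Sigma$. Then there are an embedded submanifold $\Sigma'$, isotopic to $\Sigma$ and equal to it outside $B$, and a neighborhood of $\Sigma'$ in the $C^N$ topology, $N=N(d)$, such that every smooth $\Sigma_0$ in this neighborhood has the following properties.

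a) The solution of \eqref{smcf} has a finite maximal time of existence $T$, and
\[
\sup_{\Sigma_t}|\bh|\sim\frac{\big(c_d|\log(T-t)|\big)^{1/4}}{\sqrt{2(T-t)}}\qquad\text{as }t\to T .
\]

b) Let $\ep=(c_d|\log(T-t)|)^{-1/2}$ and $\la=(2(T-t)/\ep)^{1/2}$. After a fixed rigid motion, the part of $\Sigma_t$ at distance $O(\la)$ from the origin is a tube, and locally uniformly in $(y,\theta)$
\[
\frac{z(t,\la y,\theta)}{\la}\to\sqrt{1+\frac{|y|^2}k},\qquad
\frac{R(t,\la y,\theta)}{\ep\la}\to\sqrt{1+\frac{(k+1)|y|^2}{k^2}} .
\]
\end{thm}

We add some comments.
\begin{itemize}
\item Data with global solutions are therefore not dense in any isotopy class.
\item The perturbations are arbitrary smooth ones, neither symmetric nor analytic. The profile and the constant in the rate do not depend on them.
\item We have not computed $d_0$. The proof uses that $d$ is large in several places, and it does not address low dimensions.
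\end{itemize}

\subsection{An overview of the paper}
A thin tube around a hypersurface of $\R^d$ moves with normal speed about $1/R$. In Section~\ref{s:eq} we show that, to leading order, the arrival time of the hypersurface is a harmonic function whose gradient has length $R$. Thus a pinch is a critical point of a harmonic function, and a nondegenerate critical point survives perturbation. At the next order the Hessian drifts on a logarithmic time scale. For large $d$ this drift makes the tube thinner and its core rounder. The approximation is analogous to the slender jet theory of \cite{TK}.

The main obstacle is the Rayleigh--Plateau instability. In a tube of aspect ratio $\ep$, a wave may grow by a factor $e^{C/\ep}$ while the shrinking of the neck carries it through the unstable band. A similar effect is familiar for liquid threads \cite{BSN}. In Section~\ref{s:sym} we construct analytic symmetric approximate solutions with much smaller errors, by solving a frequency truncated equation with a forcing term. The forcing is later used to move the unstable frequencies out of the remainder and into the approximate solution. This resembles the nudging method of data assimilation \cite{AOT}.

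In Section~\ref{s:lin} we prove decay for the linearized flow, with a loss of derivatives. For the first angular mode this reduces to a wave equation. The higher modes see a potential barrier at the neck and decay at the rate of a barrier top resonance, compare \cite{Sj}. We capture this with commutator expansions in the style of \cite{HSS}.

In Section~\ref{s:en} we set up a bootstrap and recover the lost derivatives from geometric energies with a normal form correction, in the spirit of \cite{HITW}. The highest energy is allowed to grow, as for quasilinear waves with trapping \cite{MS}. The bootstrap is closed in Section~\ref{s:end}.

\section{The equations for thin tubes}\label{s:eq}

Here we derive the equations for tubes, and compute the first two terms in their slender expansion.

\subsection{Tubes}
For a tube $U=(R,z)$ put $\pa=(\nab_x,R^{-1}\pa_\theta)$. We call $\pa U$ the slopes of the tube. The flow takes the form
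\begin{equation}\label{graph}
U_t=\NN(U)=\mathcal A(\pa U)\,\pa^2U+R^{-1}\mathcal B(\pa U)
\end{equation}
with smooth $\mathcal A,\mathcal B$. A tube is \emph{symmetric} if $U$ does not depend on $\theta$. Its volume is then $2\pi\int R\,\WW(\nab z,\nab R)\,dx$, where
\[
\WW(p,q)=\big((1+p\cdot p)(1+q\cdot q)-(p\cdot q)^2\big)^{1/2}.
\]
By the first variation formula, for the appropriate orientation \eqref{smcf} becomes
\begin{equation}\label{sym}
RR_t=-\dv(R\WW_p),\qquad Rz_t=-\WW+\dv(R\WW_q).
\end{equation}
Given parameters $\ep,\la>0$, a center $X_0\in\R^d$ and a time $t_0$, we use the variables
\begin{equation}\label{scale}
(x,z)=X_0+\la(y,\zeta),\qquad R=\ep\la r,\qquad t=t_0+\ep\la^2\si .
\end{equation}
In these variables we write $U=(r,\zeta)$, and \eqref{sym} is the system $U_\si=\NN_\ep(U)$ given by
\begin{equation}\label{syme}
r_\si=-r^{-1}\dv(r\WW_p),\qquad \zeta_\si=-r^{-1}\WW+\ep r^{-1}\dv(r\WW_q),\qquad (p,q)=(\nab\zeta,\ep\nab r).
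\end{equation}
It is even in $\ep$. For $\ep=0$ it has the solution $U_*=(r_*,\zeta_*)$,
\begin{equation}\label{model}
r_*=(1-2\si+\mu\, y\cdot y)^{1/2},\qquad \zeta_*=(1-2\si+y\cdot y/k)^{1/2},\qquad \mu=\frac{k+1}{k^2}.
\end{equation}
When no time is indicated, $U_*$ is evaluated at $\si=0$.

\subsection{The hodograph transform}
We now regard $\Theta=\frac12-\si$ and $r$ as functions of $X=(y,\zeta)$. The action $\int(r\WW+\frac12r^2\zeta_\si)\,dy\,d\si$ of \eqref{syme} turns into
\[
\int\big(r\mathcal G-\tfrac12r^2\big)dX,\qquad \mathcal G^2=|\nab\Theta|^2+\ep^2|\nab r\wedge\nab\Theta|^2 .
\]
Let $\mathbf u=|\nab r|^2\nab\Theta-(\nab r\cdot\nab\Theta)\nab r$ and $\mathbf v=|\nab\Theta|^2\nab r-(\nab r\cdot\nab\Theta)\nab\Theta$. The Euler--Lagrange equations are
\[
r=\mathcal G-\ep^2\dv(r\mathbf v/\mathcal G),\qquad \dv\big(r(\nab\Theta+\ep^2\mathbf u)/\mathcal G\big)=0 .
\]
Hence, for solutions with bounded derivatives and with $|\nab\Theta|\approx1$,
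\begin{equation}\label{hodo}
r=|\nab\Theta|+O(\ep^2),\qquad
\Delta\Theta=\ep^2\mathcal E[\Theta]+O(\ep^4),\qquad
\mathcal E[\Theta]=\nab\Theta\cdot\nab\frac{\dv\mathbf v}{|\nab\Theta|}-\dv\mathbf u ,
\end{equation}
where $r$ is replaced by $|\nab\Theta|$ in $\mathcal E$. The same holds for holomorphic solutions, with squares taken in the complex bilinear sense.

In particular, each traceless symmetric matrix $A$ near $A_*=\diag(-I/k,1)$ gives a solution $\Theta=\frac12X\cdot AX$, $r=|AX|$ for $\ep=0$. We denote it by $U_A$, so that $U_*=U_{A_*}$. To compute $\mathcal E$ on it, put $p=AX$ and $m_j=p\cdot A^jp/p\cdot p$. Then $p\cdot\nab m_j=2(m_{j+1}-m_1m_j)$, and
\begin{align*}
\mathbf u&=m_2p-m_1Ap,& \dv\mathbf u&=-m_1\tr A^2,\\
\mathbf v&=|p|(Ap-m_1p),& \dv\mathbf v&=|p|(\tr A^2-m_2+m_1^2).
\end{align*}
Therefore
\begin{equation}\label{EA}
\mathcal E_A:=\mathcal E[\tfrac12X\cdot AX]=m_1\tr A^2-2(m_3-3m_1m_2+2m_1^3).
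\end{equation}

\subsection{The logarithmic correction}
The function $\mathcal E_A$ is homogeneous of degree zero, so it resonates with harmonic quadratic polynomials.

\begin{lemma}\label{l:corr}
Let $k$ be large and $A=\diag(-\mathsf B,1)$, with $\mathsf B$ symmetric and $\|\mathsf B-I/k\|\le1/(2k)$. There are a solution $\Theta_A$ of $\Delta\Theta_A=\mathcal E_A$, holomorphic in $\mathsf B$ and in $\{|y|<\sqrt k|\zeta|,\ \re\zeta>0\}$, and a harmonic quadratic form $\mathcal Q_A$, such that
\begin{equation}\label{loghom}
\Theta_A(\tau X)=\tau^2\big(\Theta_A(X)+\mathcal Q_A(X)\log\tau\big),\qquad\tau>0 .
\end{equation}
The construction is $O(k)$ equivariant. If $\mathsf B=\diag(\beta_i)$, then $\mathcal Q_A=\sum q_i(\zeta^2-y_i^2)$, where, with constants independent of $k$,
\begin{equation}\label{qi}
q_i=\beta_i^2+O(k^{-3}),\qquad q_i-q_j=(\beta_i-\beta_j)\big(\beta_i+\beta_j+O(k^{-2})\big).
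\end{equation}
\end{lemma}

\begin{proof}
We use \eqref{EA} to define $\mathcal E_A$ for all complex symmetric $\mathsf B$ with $\|\mathsf B-I/k\|\le1/k$. It is bounded for $|y|\le k|\zeta|/4$. Thus $\mathcal E_A=\sum f_l(y)\zeta^{-2l}$, with $f_l$ homogeneous of degree $2l$ and $|f_l|\le C(Ck^{-2})^l$ on the complex unit ball. Set
\[
\Theta_A=\sum_{l\ge0}\sum_{i=0}^l(-\Delta_y)^if_l\cdot\pa_\zeta^{-2i-2}\zeta^{-2l},
\]
with antiderivatives of the form $\zeta^j(c+c'\log\zeta)$. On homogeneous polynomials of degree $n$, the operator $\Delta_y$ has norm at most $kn(n-1)$ for the supremum norm on the ball. The antiderivatives cancel the resulting factorials up to a power of $l$. So for $|\zeta|=1$ the $(l,i)$ term is $O((Ck^{-2})^lk^i|y|^{2l-2i})$, and the series converges.

Logarithms occur only for $i=l-1,l$. The coefficient $\mathcal Q_A$ of $\log\zeta$ is therefore quadratic, and it is harmonic because $\mathcal E_A$ contains no logarithm. Its restriction to $\zeta=0$ is $-f_1+O(k^{-3}|y|^2)$. For diagonal $\mathsf B$ it is even in each $y_i$, and \eqref{EA} gives
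\[
f_1=\sum\beta_i^2y_i^2\big(2(1+\beta_i)^3-(1+\beta_i)\tr A^2\big)=\sum\beta_i^2\big(1+O(k^{-1})\big)y_i^2 .
\]
This is the first part of \eqref{qi}. The second follows from Cauchy's estimate in $\beta$, since $q_j$ is obtained from $q_i$ by exchanging $\beta_i$ and $\beta_j$.
\end{proof}

For any traceless $A$ near $A_*$ with top eigenvalue $1$, we define $\Theta_A$ and $\mathcal Q_A$ by rotating the top eigenvector to the $\zeta$ axis. They depend smoothly on $A$.

\subsection{Constants}
A constant is \emph{absolute} if it does not depend on $k$. We choose, in this order: large absolute constants $M$ and $\rho\gg M^2$; the dimension $k\gg\rho^2$; a small $\de$; the constants of Proposition~\ref{p:lin}; even integers $N_0\ll N_1\ll N_2\ll N_3$; the initial aspect ratio $\ep_0$; and the initial length $\la_0$. Implicit constants, and the letters $C,c>0$, may depend on everything chosen before $\ep_0$. We write $o(1)$ for quantities which tend to zero with $\ep_0$, uniformly in time.

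\section{Symmetric approximate solutions}\label{s:sym}

In this section we solve a truncated version of \eqref{syme} up to the singular time. We first treat one time step, and then iterate.

\subsection{The truncated equation}
Let $P$ be a smooth radial Fourier multiplier, with values in $[0,1]$, which equals $1$ for $\ep|\eta|\le10M$ and vanishes for $\ep|\eta|\ge11M$. A function is \emph{$\ep$-limited} if its Fourier transform is supported in $\ep|\eta|\le12M$. For holomorphic functions on $\Omega_a=\{y\in\C^k:|\im y|<a\}$ put $|f|_a=\sup_{\Omega_a}\jy^{1/2}|f|$. Localizing with Gaussians and shifting contours in the Fourier integral, we get
\begin{equation}\label{tail}
|(1-P)f|_{a'}\lesssim\ep^{-C}e^{-10M(a-a')/\ep}|f|_a,\qquad 0\le a'<a ,
\end{equation}
where $\Omega_0$ means $\R^k$. We consider
\begin{equation}\label{trunc}
U_\si=P\NN_\ep(U)+\Phi,\qquad U(0)=U_0=(r,\zeta).
\end{equation}
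The data are real on $\R^k$, holomorphic in $\Omega_\rho$, and satisfy
\begin{equation}\label{H}
\begin{aligned}
&|\nab^2(\zeta-\zeta_*)|_\rho\le\de^2,\quad |\nab^2(r-r_*)|_\rho\le\de,\quad \big(|U_0-U_*|+|\nab(U_0-U_*)|\big)\big|_{y=0}\le\de,\\
&r\ge r_*/2\quad\text{and}\quad|\nab\zeta|+\ep|\nab r|\le2k^{-1/2}\quad\text{on }\R^k .
\end{aligned}
\end{equation}

\begin{lemma}\label{l:step}
Let $\ep\ll\de^2$, assume \eqref{H}, and let $\Phi$ be $\ep$-limited with $|\Phi|_\rho\le\de$.

a) The equation \eqref{trunc} has a solution for $0\le\si\le1/4$, with
\[
|U(\si)-U_0-U_*(\si)+U_*(0)|_{0.96\rho}\lesssim\de .
\]
If $\Phi=0$, the solution is holomorphic in the disc $|\si|<1/4$, with the same bound. If also $U_0=U_*$, the bound improves to $O(\ep^2)$.

b) Let $\rho/2\le a\le0.95\rho$. Along a segment $[0,\si]$ on which $U$ is defined, let $\tilde U-U$ be $\ep$-limited, with $|\tilde U-U|_a\lesssim\de$. Then
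\[
|\tilde U-U|_{a-\rho/20}\lesssim|\tilde U(0)-U_0|_a+\sup|\tilde U_\si-P\NN_\ep(\tilde U)-\Phi|_a .
\]
\end{lemma}

\begin{proof}
The point is that the radius of analyticity decreases at a speed which does not depend on $k$. Put $V=U_0+P(U_*(\si)-U_*(0))$. Since $k\gg\rho^2$, \eqref{H} shows that in $\Omega_{\rho-1/2}$ the tube $V$ satisfies
\begin{equation}\label{coef}
|r|\ge\tfrac13,\quad |\nab\zeta|+\ep|\nab r|\le\tfrac1{10},\quad |r|\gtrsim\jy,\quad|\nab r|\lesssim\jy^{1/2},\quad|\nab^2V|\lesssim\jy^{-1/2}.
\end{equation}
These bounds persist under perturbations of size $O(\de\jy^{-1/2})$ in $C^2$. Comparing \eqref{syme} term by term with the equation for $U_*$ gives $|V_\si-P\NN_\ep(V)|_{\rho-1/2}\lesssim\de$. This residual is $O(\ep^2)$ if $U_0=U_*$.

Linearize $P\NN_\ep$ at a tube satisfying \eqref{coef}. For an $\ep$-limited variation $v$, put $w=(v_r,v_\zeta,\nab v_\zeta)$. The linearized system has the form
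\[
\pa_\si v_r=\dv F_1+F_0,\qquad\pa_\si v_\zeta=F_2,\qquad\pa_\si\nab v_\zeta=\nab F_2,
\]
where $F_0=P(O(w))$ and
\begin{align*}
F_1&=-P\big(\WW_{pp}\nab v_\zeta+\WW_{pq}\,\ep\nab v_r+r^{-1}\WW_pv_r\big),\\
F_2&=\ep P\dv\big(\WW_{qp}\nab v_\zeta+\WW_{qq}\,\ep\nab v_r\big)+P\big(\mathbf c\cdot(v_r,\nab v_\zeta,\ep\nab v_r)\big).
\end{align*}
The operator norms of the coefficients in $F_1,F_2$ are bounded by absolute constants. Fix $y_0\in\R^k$, and take all $L^2$ norms with the weight $\omega=\langle y_0\rangle^{1/2}\langle\re y-y_0\rangle^{-k}$. Our multipliers commute with $\omega$ up to relative errors $O(\ep)$. By Plancherel's theorem, on each plane $\im y=\mathrm{const}$ we get $\|F_1\|+\|F_2\|\le C_*M^2\|w\|$, with $C_*$ absolute.

For holomorphic $f,g$, Stokes' formula gives
\[
\int_{\Omega_a}\omega^2\,\pa_jf\,\bar g=-\frac i2\int_{\pa\Omega_a}\omega^2\frac{\im y_j}{a}f\bar g-\int_{\Omega_a}\omega\,\pa_j\omega\,f\bar g .
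\]
Along any ray in the $\si$ plane, let the radius decrease with speed $\rho/10$. Then
\[
\frac d{d|\si|}\|w\|_{L^2(\Omega)}^2\le\Big(2C_*M^2-\frac\rho{10}\Big)\|w\|^2_{L^2(\pa\Omega)}+C\|w\|_{L^2(\Omega)}^2\le C\|w\|^2_{L^2(\Omega)} .
\]

On $\ep$-limited functions the operator $\ep\nab$ is bounded. So the equation for $v=U-V$ is a quasilinear first order system for $w$, with coefficients depending smoothly on $w,\ep\nab w,\ep^2\nab^2w$. Differentiate it up to $2k+10$ times, apply the last inequality and Moser's estimates, and take the supremum in $y_0$. As long as $v$ is small, this bounds $v$ by its data and by the residual. Starting from the radius $\rho-1$, we obtain the bounds in a). Existence and holomorphy follow, because \eqref{trunc} is an ODE for the $\ep$-limited function $v$. The same estimate for $\tilde U-U$, starting from the radius $a-1$, gives b).
\end{proof}

\subsection{The iteration}
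Put $\vartheta=9/10$. We construct a family $U^a(t)$ of symmetric tubes, continuous in $t$, as follows. The $n$-th step $[t_n,t_{n+1}]$ uses the variables \eqref{scale} with parameters $(\ep_n,\la_n,X_n,t_n)$. In these variables it is the interval $0\le\si\le(1-\vartheta^2)/2$, on which $U^a$ solves \eqref{trunc}. We start with $t_0=0$, $X_0=0$ and $U^a=U_*$.

\begin{prop}\label{p:sym}
Assume that at each step $\Phi$ is real and $\ep_n$-limited, with $|\Phi|_\rho\le e^{-1/\ep_n}$. Then the parameters, together with matrices $A_n=A_*+o(1)$, can be chosen inductively so that the following hold.

a) The bounds \eqref{H} hold at the start of each step. During the step $U^a=U_*+o(1)$ locally uniformly in $\Omega_{0.95\rho}$. On $\R^k$ we have $r\ge(1-o(1))r_*$ and $|\nab\zeta|+\ep_n|\nab r|\le k^{-1/2}+o(1)$.

b) Near $y=0$, $U^a$ differs by $O(e^{-1/\ep_n})$ from the solution $U^0$ of \eqref{trunc} with the same data and $\Phi=0$. There $U^0=U_{A_n}+O(\ep_n^2)$, as holomorphic functions of $(\si,y)$.

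c) We have $\la_{n+1}=(\vartheta+O(\ep_n^2))\la_n$, $X_{n+1}=X_n+O(\ep_n^2\la_n)$, $\ep_1=\ep_0+O(\ep_0^3)$, and $\ep_{n+1}^{-2}-\ep_n^{-2}\approx1$ for $n\ge1$. As $n\to\infty$, $A_n$ converges to a rotation of $A_*$, and $\ep_n^{-2}\sim2c_d|\log\la_n|$. Here $c_d=2\sum q_i$, evaluated at $A_*$.
\end{prop}

\begin{proof}
\emph{Step 1: The time function.} By Lemma~\ref{l:step}, the hodograph transform $\Theta_n$ of $U^0$ is holomorphic and bounded in $\mathcal O=\{|y|<40,\ |\zeta-1|<1/5\}$. By \eqref{tail} it satisfies \eqref{hodo} on compact subsets of $\mathcal O$. Put
\[
\Psi_n=\Theta_n-\tfrac12X\cdot A_nX-\ep_n^2\Theta_{A_n},
\]
and let $h_n$ be the harmonic function with the same Cauchy data as $\Psi_n$ on $\zeta=1$.

For $|\omega|=1$, the substitution $X=(y_0+i\omega\xi,1+\omega\tau)$ turns $\Delta$ into a multiple of the wave operator in the real variables $(\xi,\tau)$. Thus Cauchy data on $|y|<a$ determine and control a harmonic function on compact subsets of $|y|+|\zeta-1|<a$, and Duhamel's formula applies in the same way. In particular $h_n$ is holomorphic on the complex ball $B_3=\{|X|\le3\}$. Write $h_n=h_n'+h_n''$, where $h_n'$ is the Taylor polynomial of degree two at $X=0$. Along with \eqref{H}, our induction hypothesis is that on $B_3$
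\begin{equation}\label{ind}
|h_n''|\le C_1\ep_n^2,\qquad |h_0'|\le C_1\ep_0^2,\qquad |h_n'|\lesssim\ep_n^{2+\alpha}\quad(n\ge1),
\end{equation}
with a small $\alpha>0$. For $n=0$ and $A_0=A_*$ this follows from Lemma~\ref{l:step}.

Since $\Delta\Psi_n=O(\ep_n^2)$, Duhamel's formula and \eqref{ind} give $\Psi_n=O(\ep_n^2)$ for $|y|<2$, $|\zeta-1|<0.15$. With Lemma~\ref{l:step}b), this proves b). By the two constants theorem, $\Psi_n=O(\ep_n^\alpha)$ for $|y|<30$, $|\zeta-1|<0.18$, which fixes $\alpha$. The same theorem gives $U^a=U_*+o(1)$ on bounded subsets of $\Omega_{0.95\rho}$. Returning to \eqref{hodo}, we find $\Delta\Psi_n=O(\ep_n^{2+\alpha})$, and so
\begin{equation}\label{Psi}
\Psi_n=h_n+O(\ep_n^{2+\alpha})\qquad\text{for }|y|<20,\ |\zeta-1|<0.15 .
\end{equation}

\emph{Step 2: The new parameters.} Complete the square,
\[
\tfrac12X\cdot A_nX+h_n'+\ep_n^2\mathcal Q_{A_n}\log\vartheta=c'+\tfrac\tau2(X-X')\cdot A_{n+1}(X-X'),
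\]
where $A_{n+1}$ has top eigenvalue $1$. Define
\[
\ep_{n+1}=\tau\ep_n,\qquad X_{n+1}=X_n+\la_nX',\qquad\tau(\la_{n+1}/\la_n)^2=\vartheta^2-2c' .
\]
All of $c'$, $X'$, $\tau-1$, $A_{n+1}-A_n$ are $O(\ep_n^2)$. We verify \eqref{H} for the next step in Step 3.

By Lemma~\ref{l:step}b) and \eqref{tail}, the unforced solutions of steps $n$ and $n+1$ are exponentially close for complex times $|\si|\le1/10$ of the new step. Hence \eqref{loghom} and \eqref{Psi} show that for $|y|<10$, $|\zeta-1|<0.03$,
\[
\Psi_{n+1}(X)=\tau^{-1}\tilde\vartheta^{-2}h_n''(X'+\tilde\vartheta X)+O(\ep_n^{2+\alpha}),\qquad\tilde\vartheta=\la_{n+1}/\la_n .
\]
The first term is harmonic, so the same formula holds for $h_{n+1}$ on $B_3$. Replacing $X'$ by $0$ there costs $O(\ep_n^4)$. As $h_n''$ vanishes to third order, the Schwarz lemma bounds that term by $(\vartheta+o(1))C_1\ep_n^2$. This proves \eqref{ind} for $n+1$.

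Let $-\beta_i$ be the negative eigenvalues of $A_n$ and $b_i=\ep_n\beta_i$, so that $\ep_n=\sum b_i$. For $n\ge1$, one step changes these numbers by
\[
b_i\mapsto b_i-2|\log\vartheta|\,\ep_n^3q_i+O(\ep_n^{3+\alpha}).
\]
Summing, $\ep_{n+1}^{-2}-\ep_n^{-2}=4|\log\vartheta|\sum q_i+O(\ep_n^\alpha)$. By \eqref{qi}, $q_i/\beta_i-q_j/\beta_j=(\beta_i-\beta_j)(1+O(k^{-1}))$. So $\varrho_n=\log(\max b_i/\min b_i)$ satisfies
\[
\varrho_{n+1}\le(1-c\ep_n^2)\varrho_n+C\ep_n^{2+\alpha}.
\]
The Hessian of $\mathcal Q_{A_n}$ commutes with $A_n$, so the top eigenvector moves by $O(\ep_n^{2+\alpha})$. Since $\sum\ep_n^2=\infty$ and $\sum\ep_n^{2+\alpha}\lesssim\ep_0^\alpha$, we obtain $A_n=A_*+o(1)$ and c).

\emph{Step 3: The far field.} In the old variables the new domain $\Omega_\rho$ lies in $\Omega_{0.91\rho}$, which leaves room for Cauchy estimates. For bounded $y$, \eqref{H} follows from Step 1. For large $y$, \eqref{syme} and \eqref{coef} give first
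\[
|\nab^2\zeta_\si|\lesssim\ep_n\jy^{-1/2}+\jy^{-1},\qquad\text{and then}\qquad
|\nab^2r_\si|\lesssim(\de^2+\ep_n)\jy^{-1/2}+\jy^{-1}.
\]
Also $\nab^2U_*=O(\jy^{-1})$. For large $y$, the change of variables multiplies the constant in a bound $|\nab^2U|\le C\jy^{-1/2}$ by a factor close to $\vartheta^{1/2}<1$. This restores the first line of \eqref{H} for $|y|\ge C(\de)$.

Finally fix a real point $x$ and a large $Y_0$. Follow $x$ from the last step at which $|y|\le Y_0$, or from $t=0$ if there is none. At that time $U^a$ is close to $U_*$. Afterwards $|y|$ grows geometrically, while $\log R$ and the slopes change by $O(\jy^{-1/2})$ per step. The total change is $O(Y_0^{-1/2})$. As $\ep_n$ decreases for $n\geq1$, this gives the remaining bounds in a) and in \eqref{H}.
\end{proof}

\section{Decay for the linearized problem}\label{s:lin}

Our goal here is a decay estimate for the linearization at a symmetric tube, uniformly in the angular frequency.

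\subsection{The linearized equation}
Let $\bar U=(\bar R,\bar z)$ be a family of symmetric tubes which is close to $U^a$ near the neck. Let $\bar x(t)$ be the minimum point of $\bar R$ there, and define
\begin{equation}\label{par}
\frac1\la=\Delta\bar z(\bar x),\quad\ep\la=\bar R(\bar x),\quad\ka=\frac1\ep,\quad ds=\frac{dt}{\ep\la^2},\quad y=\frac{x-\bar x}\la,\quad r=\frac{\bar R}{\ep\la}.
\end{equation}
The normal part $V$ of a variation of a solution satisfies
\begin{equation}\label{jacobi}
D_tV=J\big(\Delta^\perp V+\langle\bh^{ij},V\rangle\bh_{ij}\big),
\end{equation}
where $D_t$ is the covariant derivative along normal trajectories. The flow preserves the volume form along these trajectories.

Let $e_1$ be the normalized projection of the radial vector $\pa_R$ to the normal plane, and $e_2=Je_1$. By reflection symmetry this frame is parallel in $\theta$. Write the induced metric as $g+\bar R^2d\theta^2$. The $\theta\theta$ component of $\bh$ contributes $\bar R^{-2}(1-|\nab\bar R|_g^2)\,e_1\otimes e_1$ to the potential in \eqref{jacobi}. To a variation $u$ of $(R,z)$ with normal part $V$ we associate
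\[
\phi=\MM u=\la^{-1}(r\sqrt{\det g})^{1/2}\big(\langle V,e_1\rangle,\langle V,e_2\rangle\big).
\]
For the coefficient of $\cos\ell\theta$ or $\sin\ell\theta$, \eqref{jacobi} becomes
\begin{equation}\label{lin}
\begin{gathered}
D_s\phi=-\ep JL\phi+B\phi,\qquad D_s=\pa_s+b\cdot\nab+\tfrac12\dv b,\qquad B=-\tfrac12\pa_s\log(\ep\la^{k+3})+a_0J,\\
L=-\pa_ig^{ij}\pa_j+\ep^{-2}r^{-2}\diag(\ell^2-1,\ell^2)+J(a^j\pa_j+\pa_ja^j)+\mathbf c .
\end{gathered}
\end{equation}
Here $b+b_0$ is the velocity of the normal trajectories in the $y$ variable, with $b_0(s)$ chosen so that $b=0$ at $y=0$. The term $b_0\cdot\nab$ is included in $L$, where it contributes a multiple of $b_0/\ep$ to $a$. Apart from this, $a$ and $a_0$ are connection coefficients of the frame. The coefficient $a_0$ is bounded by $|\nab\bar R|$ times the rate at which the tangent plane turns. The symmetric matrix $\mathbf c$ collects the other terms of order zero.

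If $E=\bar U_t-\NN(\bar U)$ is not zero, we compute $b$ and $a_0$ from the velocity $\NN(\bar U)$. Then \eqref{lin} differs from $u_t=\NN'(\bar U)u$ only by a term which is bilinear in $(E,\nab E)$ and $u$.

Let a dot denote $\pa_s+b\cdot\nab$. We assume that the coefficients are defined for all $y\in\R^k$, after a modification for $|y|\ge e^{\ka}$, and that they have the following properties. The $O(\cdot)$ and $o(\cdot)$ bounds are required together with $N_1/2$ derivatives in $y$.
\begin{enumerate}
\item[(L1)] $g,a,\mathbf c,\dot g,\dot a,\dot{\mathbf c},\nab b,a_0$ are $O(1)$, and $r,\dot r,a_0/\ep$ are $O(r)$. Also $\jy\lesssim r\lesssim\jy^2$, $|\nab r|\lesssim r\jy^{-1/2}$, $\ep\lesssim\ep_0$ and $\ep_s=O(\ep^3)$.
\item[(L2)] At $y=0$ we have $b=0$, $r=1$, $\nab r=0$. Everywhere $r\ge1/4$ and $c\min(1,|y|^2)\le\dot r/r\le2$, and the matrices $g-I$, $\dot g$, $\nab b-I$ have operator norm at most $1/10$.
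\item[(L3)] Locally in $y$, in the variables \eqref{scale}, $\bar U$ and its time derivative differ by $o(1)$ from those of $U_*$, and $E=O(\ep^{10})$.
\end{enumerate}
For the model $U_*$ one has $\la_s/\la=-1$ and $b=y+y/(kr_*^2)$, and (L2) holds since $k$ is large.

The equation is modified in the two lowest modes. For $\ell=0$ we add $-\DD\phi$ to its right hand side, where
\begin{equation}\label{damp}
\DD=\Op\Big(\chi_\ep\big(\Gamma+\ep^{-1}r^{-2}J\diag(1,0)\big)\Big),\qquad\chi_\ep=\chi_1(\ep y)\chi_1(\ep\eta/M).
\end{equation}
Here $\Op$ is the Weyl quantization, $\Gamma$ is a large constant, and $\chi_1$ is a radial cutoff which equals $1$ on the unit ball and is supported in its double.

For $\ell=1$ we use the Killing fields which translate the factor $\C$, or rotate it into $\R^d$ about the point $(\bar x,\bar z(\bar x),0)$. For each of $\cos\theta$, $\sin\theta$ there are $k+2$ of them. We cut them off where the coefficients are modified. We add to the right hand side the linear combination $Z$ of these fields which preserves the constraints
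\begin{equation}\label{orth}
\phi_1=\phi_2=0,\quad\nab\phi_1=0\qquad\text{at }y=0 .
\end{equation}
With $m$ a large integer, we work with the norms
\[
\|\phi\|_j=\sum_{|\beta|+i\le j}\big\|\jy^{-4m}\pa_y^\beta(r^{-1}\pa_\theta)^i\phi\big\|_{L^2(dy\,d\theta)} .
\]

\begin{prop}\label{p:lin}
There are $m\gg k$, $j_0$, $\Gamma$, $C$ and $0<\ga<1/2$, depending only on $k$, such that under the above assumptions the solutions satisfy
\[
\|\phi(s)\|_m\le\Big(\max_{[s',s]}\ka\Big)^Ce^{-2\ga(s-s')}\|\phi(s')\|_{j_0},\qquad s\ge s',
\]
uniformly in $\ell\ge0$.
\end{prop}

The proof occupies the rest of the section. We use the Weyl--H\"ormander calculus for slowly varying temperate metrics \cite[Ch.~18]{Ho}, \cite{BC}. The facts needed are the composition formula, boundedness on the associated Sobolev spaces, the sharp G\aa rding inequality, and the invertibility of elliptic operators within the calculus when the Planck function is small. Each application involves finitely many seminorms.

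\subsection{A weighted energy and the mode \texorpdfstring{$\ell=0$}{0}}
For $\ell\ge1$ let $V_1,V_2$ be the diagonal potentials in $L$. For $\ell=0$ we include the second part of $\DD$ in $L$, so that $V_1=-\ep^{-2}r^{-2}(1-\chi_\ep)$ and $V_2=0$. With a large constant $K$ put
\[
L_K=L+K^2,\qquad\La_i^2=K^2+|\eta|_g^2+V_i .
\]
A prime will denote the commutator with $D_s$. On symbols it stands for $\pa_s+\{b\cdot\eta,\cdot\}$. By (L2), $(|\eta|_g^2)'\le-|\eta|_g^2$ and $b\cdot y\ge\frac9{10}|y|^2$. For $\ell\ge1$ we have $V_i'=-(2\dot r/r+o(1))V_i$. For $\ell=0$,
\[
|V_1|+|V_1'|\le C_*M^{-2}|\eta|^2+C
\]
with $C_*$ absolute. We fix $M$ so that $C_*M^{-2}\le1/10$.

We use the metric $\mathfrak g_1=dy^2+\La_1^{-2}d\eta^2$. By (L1) it is slowly varying and temperate, uniformly in $\ep$ and $\ell$, and $\La_1,\La_2,\jy$ are admissible weights. Its Planck function is $\La_1^{-1}\lesssim K^{-1}$. A matrix symbol has order $\mathfrak m$ if its $(i,j)$ entry lies in $S(\mathfrak m\La_j/\La_i)$. Let $\HH$ be the Hilbert space with norm
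\[
\|\psi\|^2=\langle L_K\psi,\psi\rangle_{L^2}\approx\sum\|\Op(\La_i)\psi_i\|^2_{L^2}.
\]
From now on inner products are taken in $\HH$. The operator $JL_K$ is skew-adjoint on $\HH$, and has symbol $J\diag(\La_1^2,\La_2^2)$ modulo order $\La_2$. So $G=-(JL_K)^2$ is positive, and has the \emph{scalar} principal symbol $\La_1^2\La_2^2$. Define
\[
W=G^{2m}(G+|y|^4)^{-m},\qquad\text{with principal symbol}\quad\varpi=\frac{(\La_1\La_2)^{4m}}{(\La_1^2\La_2^2+|y|^4)^m}.
\]
Note that $(\La_1\La_2)^{2m}\lesssim\jy^{4m}\varpi\lesssim(\La_1\La_2)^{4m}$ and $\langle\eta\rangle+\ell/r\lesssim\La_2\lesssim\ka(\langle\eta\rangle+\ell/r)$. Hence it suffices to prove decay for $\|W\phi\|$, where a fixed extra power of $G$ is allowed on the data.

As $G$ commutes with $JL_K$, the commutator of $W$ with $\ep JL_K$ comes only from $|y|^4$. Its order relative to $W$ is $\ep\La_2\jy^3/(\La_1^2\La_2^2+|y|^4)\lesssim\ep+K^{-1}$. Thus $\psi=W\phi$ solves
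\begin{equation}\label{psi}
D_s\psi=-\ep JL_K\psi+B_1\psi,\qquad B_1=\Op(\varpi'/\varpi)+B+\ep K^2WJW^{-1}+O(K^{-1}),
\end{equation}
where the error is an operator of order $1$ with seminorms $O(K^{-1})$. There is an additional term $-\Gamma\Op(\chi_\ep)\psi$ if $\ell=0$, and $WZ$ if $\ell=1$.

The form $L'$ and the operator $B$ are bounded on $\HH$, independently of $m$ and $K$. For $\ell=1$ this uses $a_0=O(\ep r)$. Let $C_0$ denote constants which bound their contribution to $\frac d{ds}\|\psi\|^2$. The term with $\ep K^2$ is $o(1)$ if $\ell\ne1$, and has order $\ep K^2+K^2/(r\La_1)$ if $\ell=1$. Finally,
\[
\frac{\varpi'}\varpi=m(2-\tau)\frac{(\La_1^2\La_2^2)'}{\La_1^2\La_2^2}-4m(1-\tau)\frac{b\cdot y}{|y|^2},\qquad\tau=\frac{\La_1^2\La_2^2}{\La_1^2\La_2^2+|y|^4}.
\]
If $|y|\ge K$, then either $|\eta|^2+V_2\ge K^2$ or $\tau\le1-c$. Taking $K$ large in terms of $m$, we deduce that
\begin{equation}\label{gain}
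\frac{\varpi'}\varpi\le1-cm\cdot
\begin{cases}
\mathbf 1_{\{|y|+|\eta|\ge2K\}},&\ell\le1,\\
\min(1,|y|^2+|\ep\eta/\ell|^2),&\ell\ge2,
\end{cases}
\end{equation}
with $c$ independent of $m$ and $K$.

For $\ell=0$ we choose $m,\Gamma\gg C_0$, and then $K$. The sharp G\aa rding inequality gives $\frac d{ds}\|\psi\|^2\le-2\|\psi\|^2$, which settles this case.

\subsection{The mode \texorpdfstring{$\ell=1$}{1}}
We normalize $\psi=\ep^{2m}W\phi$. Uniformly in $\ep$, the norm $\|\psi\|$ then controls $\tilde\phi=(\phi_1,\phi_2/\ep)$ in $H^{2m+1}_{loc}\times H^{2m}_{loc}$. The Killing fields have uniformly bounded norms, since they grow polynomially and their second components contain a factor $\ep$. The values of $(\tilde\phi,\nab\phi_1)$ at $y=0$ are uniform coordinates on the space of these fields. So the coefficients of $Z$ are bounded by the $C^3$ norm of $\tilde\phi$ near $0$.

Up to small errors, all terms in \eqref{psi} which are not absorbed by \eqref{gain} are supported in a fixed compact subset of phase space. By interpolation we obtain, for a fixed $Y_1$,
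\begin{equation}\label{LY1}
\frac d{ds}\|\psi\|^2\le-4\|\psi\|^2+C\|\tilde\phi\|^2_{L^2(|y|\le Y_1)} .
\end{equation}

On a time interval $[0,S]$, consider solutions with $\|\psi(0)\|=1$, along a sequence of backgrounds with $\ep_0\to0$. By \eqref{lin}, a subsequence of the $\tilde\phi$ converges locally uniformly. The limit solves a system with principal part $D_s\tilde\phi_1=r_*^{-2}\tilde\phi_2$, $D_s\tilde\phi_2=\Delta_g\tilde\phi_1$.

We view the limit of $\langle V,e_1\rangle$ as a function $u$ of $(x,z)$, on the region swept out by the hyperboloids $z^2-|x|^2/k=e^{-2s}$. Apart from the term $Z$, it solves a scalar second order equation. The propagation speed $1/r_*$ equals the normal speed of the hyperboloids, which determines the principal symbol. By (L3) the limits of the Killing fields are solutions, and these are all the affine functions. This determines the lower order terms, so the equation is
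\begin{equation}\label{wave}
|p|^2\Delta u-2\nab^2u(p,p)=0,\qquad p=(-x/k,z).
\end{equation}

\begin{lemma}\label{l:wave}
There is $0<\ga<1/2$ such that, modulo affine functions $u$, the norm of the Cauchy data of $e^su$ in $H^{2m+1}\times H^{2m}(|y|\le2)$ decays like $e^{-3\ga s}$ under \eqref{wave}.
\end{lemma}

\begin{proof}
All characteristics leave through $|y|=2$, so we have a semigroup. The gradient of $p/|p|$ is $O(1/(kz))$. So the usual energy estimate for the derivatives $\nab^{2m}_{x,z}u$ gains a factor $e^{-(m-C)s}$ from scaling, modulo lower order terms. Hence the essential growth bound is at most $-1$, see \cite{He}. It remains to exclude eigenfunctions on the quotient which do not decay. That is, we must show that a solution is affine if $(x\cdot\nab_x+z\pa_z-\tau)u$ is affine and $\re\tau\le1$. By the basic energy estimate we may assume $\re\tau\ge-C$, with $C$ independent of $m$.

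Project $u$ on a spherical harmonic, given by a harmonic polynomial $P_j(x)$ of degree $j$. At $z=1$, its coefficient solves an ODE in $\xi=|x|^2$ with polynomial coefficients and right hand side. The leading coefficient is a multiple of
\[
\xi\big[(1+\xi)(1+\xi/k^2)-2(1+1/k)^2\xi\big].
\]
It has simple zeros $0<\xi_1<\xi_2$, with $\xi_1<1$ and $\xi_2>k^2$. The Frobenius exponents at $\xi_1$ do not depend on $j$, and their real parts are bounded independently of $m$. As $m$ is large, our solution is holomorphic at $0$ and $\xi_1$, and hence for $|\xi|<k^2$.

Write it as $P_j(x)\sum u_i(z)|x|^{2i}$. Put $n=j+2i$ and $d_i=2i(2i+2j+k-2)$, so that $d_i\le kn(n-1)$. At $z=1$, \eqref{wave} gives
\[
u_i''=d_{i+1}u_{i+1}+\frac{4n}ku_i'+\frac{d_i-2n(n-1)}{k^2}u_i+\frac1{k^2}u_{i-1}'' .
\]
For $n\ge1$ the function $u_i'$ is a multiple of $z^{\tau-n-1}$, and for $n\ge2$ the function $u_i$ is a multiple of $z^{\tau-n}$. Therefore $n|u_i'|\le|u_i''|$ and $n(n-1)|u_i|\le|u_i''|$ at $z=1$, and
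\[
|u_i''|\le k|u_{i+1}''|+6k^{-1}|u_i''|+k^{-2}|u_{i-1}''| .
\]
The finite quantity $\sup_ik^{3i/2}|u_i''|$ is thus at most $2k^{-1/2}+6k^{-1}$ times itself. So it vanishes, and $u$ is affine.
\end{proof}

The effect of $Z$ in the limit is to subtract from a solution of \eqref{wave} its affine Taylor polynomial at $y=0$. Also, the domain of dependence of $|y|\le Y_1$ lies in $|y|\le2$ at a bounded time earlier. So in the limit the last term of \eqref{LY1} is at most $Ce^{-6\ga s}$, with $C$ independent of $S$. Choosing $S$ large and then $\ep_0$ small, we get $\|\psi(S)\|\le e^{-2\ga S}\|\psi(0)\|$. Iteration settles the case $\ell=1$.

\subsection{The modes \texorpdfstring{$\ell\ge2$}{2 and higher}}
Now the gain \eqref{gain} degenerates at $y=\eta=0$, which corresponds to the closed geodesic around the neck. We will use that the top of the potential barrier rises relative to the energy of every wave. The following lemma lets us use functions of this relative energy as weights. For $N\in\mathbb N$ and $\Xi\gg1$ put
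\[
f(q)=\big(q+\sqrt{q^2+\Xi^2}\big)^N,\qquad f_1(q)=(q^2+\Xi^2)^{-1/4},\qquad\text{so that }\ \frac{df}{dq}=Nf_1^2f .
\]

\begin{lemma}\label{l:comm}
Let $\XX\subset\HH\subset\XX^*$ be Hilbert spaces. Let $Q$ be bounded and self-adjoint on $\HH$ and bounded on $\XX$, with $\|(Q-z)^{-1}\|_{\XX\to\XX}\le C/|\im z|$ for $|\im z|\ge C$. Assume that $\ad_Q^jT:\XX\to\XX^*$ has norm $O(1)$ for $j\le 10N+20$. Then, in the norm of operators from $\XX$ to $\XX^*$,
\[
f(Q)Tf(Q)^{-1}=T+O(\Xi^{-1}),\qquad df(Q)[T]\,f(Q)^{-1}=Nf_1(Q)\big(T+O(\Xi^{-1})\big)f_1(Q).
\]
\end{lemma}

\begin{proof}
Replace $Q$ by $Q/\Xi$. Then $f,f_1$ are defined with $\Xi=1$, and $\ad_Q^jT=O(\Xi^{-j})$. On the contour $|\im z|=\langle\re z\rangle/2$, the resolvent is $O(\langle z\rangle^{-1})$ on $\XX$ and on $\XX^*$. By Cauchy's formula, holomorphic symbols of $Q$ of negative order are bounded on both spaces. Insert the identity
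\[
(z-Q)^{-1}T=\sum_{j<n}\ad_Q^jT\,(z-Q)^{-j-1}+(z-Q)^{-1}\ad_Q^nT\,(z-Q)^{-n}
\]
into Cauchy's formula, with $n=2N+5$. Up to remainders, this gives
\[
f(Q)T=\sum_{j<n}\ad_Q^jT\,\frac{f^{(j)}(Q)}{j!},\qquad df(Q)[T]=\sum_{j<n}\ad_Q^jT\,\frac{f^{(j+1)}(Q)}{(j+1)!}.
\]
Since $(Q+i)(z-Q)^{-1}$ is bounded on the contour, the remainders are $O(\Xi^{-1})$ even after multiplication by $Q+i$ on the left and by $(Q+i)^{N+1}$ on the right. For $j\ge1$, the symbols $f^{(j)}/f$ and $f^{(j+1)}/(ff_1^2)$ have negative order. This proves the first formula, and in the same way its analogue for $f_1^{-1}$. The second formula follows by using this analogue to move one factor $f_1(Q)$ to the left.
\end{proof}

\emph{Step 1: The relative energy.} Set $\hbar=\ep/\ell$, $\omega^2=1-\ell^{-2}$, and
\[
Q=\hbar^{-1}\big[(1+\omega^2)^{-1}-(1+\hbar^4G)^{-1}\big].
\]
This operator is self-adjoint on $\HH$ and commutes with $JL_K$. Modulo order $1$, the operators $Q$ and $Q'$ have scalar symbols $q$ and $q'$, where $q$ is obtained by replacing $G$ with $\La_1^2\La_2^2$. With $\mathsf z=(y,\hbar\eta)$ put
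\[
\fd^2=\hbar+\frac{|\mathsf z|^2}{1+|\mathsf z|^2},\qquad\mathfrak g_2=\fd^{-2}\mathfrak g_1,\qquad\|u\|_\XX=\|u\|+\|\Op(\hbar^{-1/2}\fd)u\| .
\]
The function $\fd$ is Lipschitz in $\mathsf z$, and $\La_1\gtrsim\hbar^{-1}\jy^{-2}$. Hence $\mathfrak g_2$ is uniformly slowly varying and temperate, with Planck function $(\La_1\fd^2)^{-1}\lesssim1$.

By (L2), $\hbar q$ and $\hbar q'$ vanish to second order at $\mathsf z=0$, up to errors $O(\hbar^2K^2)$. So $q,q'\in S(\fd^2/\hbar,\mathfrak g_2)$. Moreover the derivatives of $q$ satisfy the bounds of the class $S(\La_1\fd^2,\mathfrak g_2)$. As $q$ is scalar, it follows that $\ad_Q$ preserves the order of every operator in this calculus. Commuting $Q$ with $\Op(\hbar^{-1/2}\fd)$ gives the resolvent bound on $\XX$. Thus Lemma~\ref{l:comm} applies to $T=Q'$, and also, with $\XX$ replaced by $\HH$, to $T=B_1$.

Where $\hbar\La_1\approx1$, (L2) gives $(\hbar^4\La_1^2\La_2^2)'\le-c\fd^2+C\hbar$. Elsewhere $|\hbar q|\gtrsim1$. Therefore
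\[
q'\le-c\fd^2/\hbar+C(1+\hbar q^2).
\]
The error in the sharp G\aa rding inequality for this bound has order $(\hbar\La_1)^{-1}\lesssim1+\hbar q^2$. Hence, with constants independent of $m$ and $K$,
\begin{equation}\label{mourre}
\re\langle Q'u,u\rangle\le-c\|u\|_\XX^2+C\big(\|u\|^2+\hbar\|Qu\|^2\big).
\end{equation}

Put $v=f(Q)\psi$ and $u=f_1(Q)v$. We combine \eqref{psi}, \eqref{gain}, \eqref{mourre} and Lemma~\ref{l:comm}, using $|\hbar q|\lesssim\fd$ and $\hbar\|Qu\|^2\le\|\hbar Qv\|\|v\|$. For large $\Xi$ we get
\[
\frac d{ds}\|v\|^2\le C_0\|v\|^2-cm\|\hbar Qv\|^2-cN\|u\|_\XX^2+CN\big(\|u\|^2+\|\hbar Qv\|\|v\|\big).
\]
By interpolation $|Q|^{1/2}$ maps $\XX$ to $\HH$, so $\|v\|^2\le C\|u\|^2_\XX+\Xi\|u\|^2$. We choose $N\gg C_0$, then $m\gg N^2$, and then $K$ and $\Xi$. This yields
\begin{equation}\label{LY2}
\frac d{ds}\|v\|^2\le-6\|v\|^2-\|u\|^2_\XX+C\|u\|^2 .
\end{equation}
By the spectral theorem, $1\lesssim\hbar^{-N}f(Q)\lesssim G^{N/2}$. Indeed $|Q|\le\hbar^{-1}$, and $Q\le-c/\hbar$ unless $G\gtrsim\hbar^{-4}$. So it remains to show that $\|v\|$ decays like $e^{-s}$.

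\emph{Step 2: The limiting operators.} We use the variable $\tilde y=\hbar^{-1/2}y$, with $D=-i\nab_{\tilde y}$, and identify $\psi$ with $\hbar^{k/4-1}(\omega\psi_1+i\psi_2)$. On Schwartz functions of $\tilde y$, the norm of $\HH$ then tends to the $L^2$ norm as $\ep_0\to0$. By (L2) and (L3), on such functions
\[
\hbar^2L_K=\diag(\omega^2,1)+\hbar\big(D^2-\mu|\tilde y|^2\diag(\omega^2,1)\big)+o(\hbar),\qquad B_1=\frac{k+3}2+o(1).
\]
It follows that $Q$ converges on Schwartz functions to
\[
Q_\infty=(1+\omega^2)^{-2}H_0,\qquad H_0=(1+\omega^2)D^2-2\omega^2\mu|\tilde y|^2 .
\]
The Schwartz class is invariant under $e^{isH_0}$, so it is a core for all powers of $H_0$. Consequently, for Schwartz $\chi$ the vectors $f(Q)^{-1}\chi$ and $(ff_1)(Q)^{-1}\chi$ converge to their analogues for $Q_\infty$, and the vectors $(ff_1)(Q_\infty)^{-1}\chi$ are dense in $L^2$. Sequences which are bounded in $\XX$ are precompact as $\hbar\to0$, by Rellich's theorem. Arguing by contradiction, we find finitely many Schwartz functions $\chi_j$ such that \eqref{LY2} implies
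\begin{equation}\label{LY3}
\frac d{ds}\|v\|^2\le-6\|v\|^2+\sum_j|\langle\psi,\chi_j\rangle|^2 .
\end{equation}
This holds for each fixed $\ell$, and with one choice of the $\chi_j$ for all large $\ell$.

The pairing of $\psi$ with a Schwartz function is bounded by $\|v\|$ times a fixed seminorm. So we may pass to the limit in \eqref{psi} by duality. The leading term of $\ep JL_K$ produces a rapid phase, with frequency $\ell\omega/\hbar$. Once this phase is removed, the antilinear part of the next term oscillates rapidly and disappears in the limit. For fixed $\ell$ and $0\le s\le S$ we obtain
\begin{equation}\label{dual}
|\langle\psi(s),\chi\rangle|\le\Big(e^{(k+3)s/2}\big\|f(Q_\infty)^{-1}e^{isH}\chi\big\|_{L^2}+o(1)\Big)\|v(0)\|,
\end{equation}
where
\[
H=\frac\ell{2\omega}H_0+\frac{k+1}{2k}(\tilde y\cdot D+D\cdot\tilde y).
\]

\emph{Step 3: Bounded $\ell$.} The Hamilton flow of $H$ is hyperbolic. Its exponents $\pm\nu$ satisfy
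\[
(k\nu)^2=(k+1)^2+2(2\ell^2-1)(k+1)\ge(k+7)^2\qquad\text{for }k\ge17 .
\]
The symbol of $H_0$ decreases strictly along nontrivial orbits. It is therefore positive definite on the stable subspace. After an $O(k)$ equivariant metaplectic transformation we have
\[
e^{isH}\chi=e^{-k\nu s/2}\chi(e^{-\nu s}\xi),\qquad Q_\infty=c_1|\xi|^2+c_2(\xi\cdot D_\xi+D_\xi\cdot\xi)+c_3D_\xi^2,\qquad c_1>0 .
\]
The functions $\chi(e^{-\nu s}\xi)$, $s\ge0$, are bounded symbols of order zero. Cut one of them into pieces $\chi^\tau$ supported where $|\xi|^2=\tau+O(\tau^{3/4})$, with $\tau=1,2^4,3^4,\dots$. Then
\[
\|(Q_\infty-c_1\tau)^n\chi^\tau\|_{L^2}\lesssim_n\tau^{3n/4+k/4}\qquad\text{for all }n .
\]
So the spectral measure of $\chi^\tau$ is concentrated near $c_1\tau$, and $\|f(Q_\infty)^{-1}\chi^\tau\|_{L^2}\lesssim\tau^{k/4-N}$. This is summable if we also take $N>k$.

Thus the first term in \eqref{dual} is $O(e^{(k+3-k\nu)s/2})=O(e^{-2s})$. Now \eqref{LY3} gives $\|v(S)\|\le e^{-S}\|v(0)\|$, for $S=S(\ell)$ large and $\ep_0$ small.

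\emph{Step 4: Large $\ell$.} Let $\ell\to\infty$ and $\ep_0\to0$, and use the time $\tau=\ell s$. The limiting evolution is now $e^{-i\tau H_0/2}$, which commutes with $f(Q_\infty)$. Since $H_0$ has purely continuous spectrum, the RAGE theorem \cite[Theorem XI.115]{RS} shows that
\[
\frac1S\int_0^S\big|\langle v_0,e^{i\tau H_0/2}f(Q_\infty)^{-1}\chi_j\rangle\big|^2d\tau\to0\qquad\text{as }S\to\infty,
\]
uniformly for $\|v_0\|\le1$. Cover $0\le s\le1$ by intervals of length $S/\ell$. We find that the integral of the last term in \eqref{LY3} is an arbitrarily small multiple of $\|v(0)\|^2$. Hence $\|v(1)\|\le e^{-1}\|v(0)\|$ for all $\ell\ge\ell_0$ and all small $\ep_0$. Step 3 covers the finitely many remaining $\ell$. This completes the proof of Proposition~\ref{p:lin}.

\section{The bootstrap and the energy estimates}\label{s:en}

We now return to the full flow. In this section we choose the data, state the bootstrap assumptions, and derive bounds for the derivatives of the curvature.

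\subsection{The initial data}
Take the tube $U^a(0)$ over $|x|\le1$. Close it up over $1\le|x|\le2$ by bending $R$ down to zero. The result is an embedded sphere, which bounds a ball in a hypersurface $z=z(x)$. Orient it so that \eqref{sym} holds. Let $\Sigma'$ be its oriented connected sum, made away from the neck, with a translated and sufficiently dilated copy of $\Sigma$. Up to this dilation, which only rescales the flow, $\Sigma'$ is as in Theorem~\ref{main}.

We arrange that near the origin $\Sigma'$ consists only of the tube, and that away from the origin it converges smoothly as $\la_0\to0$. We then take $\la_0$ small, depending on $\ep_0$ and on this limit. In particular $s_0:=\log(1/\la_0)\ge\ep_0^{-2}$. The data $\Sigma_0$ are smooth and sufficiently close to $\Sigma'$ in $C^{N_3+2}$.

By \cite{So} there is a unique smooth local solution. Along normal trajectories one has \cite{SS}
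\begin{equation}\label{evol}
D_t\nab^N\bh=J\Delta\nab^N\bh+\sum_{i+j+l=N}\nab^i\bh*\nab^j\bh*\nab^l\bh .
\end{equation}
By interpolation, $\frac d{dt}\|\nab^N\bh\|_{L^2}^2\lesssim\|\bh\|_{L^\infty}^2\|\nab^N\bh\|^2_{L^2}$. So the solution continues as long as $\bh$ is bounded.

\subsection{The bootstrap assumptions}
We describe the neck as a tube $U$ in a moving Euclidean frame. Let $\bar U$ be the average of $U$ in $\theta$, and define the parameters \eqref{par} from $\bar U$, with $s=s_0$ at $t=0$. We require that the first Fourier modes of $R,\nab_xR,z$ vanish at $\bar x$. Since $\nab\bar R(\bar x)=0$, this is equivalent to \eqref{orth}. Initially we achieve it by the implicit function theorem. Afterwards we move the frame with the Killing fields of Section~\ref{s:lin}, whose coefficients $\mathfrak a(s)$ are found by differentiating the constraints.

Let $\bar F=(\bar x,\bar z(\bar x),0)$ and $Y=\langle(F-\bar F)/\la\rangle$. Let $\chi=\chi_0(\log\jy/(\ga s))$ be a cutoff which equals $1$ for $\jy\le e^{\ga s/4}$ and vanishes for $\jy\ge e^{\ga s/2}$. Put
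\[
\phi^0=\MM\chi(\bar U-U^a),\qquad\phi^{\ne}=\MM\chi(U-\bar U).
\]
Here $U^a$ is given by Proposition~\ref{p:sym}. Its forcing term is, in the original variables,
\begin{equation}\label{force}
(\ep\la^2)^{-1}P_1\chi\MM^{-1}\DD\phi^0 ,
\end{equation}
where the multiplier $P_1$ in $y$ equals $1$ for $\ep|\eta|\le3M$ and vanishes for $\ep|\eta|\ge4M$. For a given solution $\Sigma_t$ this term is affine in $U^a$, so \eqref{trunc} remains an ODE.

On an interval starting at $t=0$ we assume the following, with a large constant $C_2$.
\begin{enumerate}
\item[(B1)] The part of $\Sigma_t$ where $Y\le e^{\ga s}$ is a tube, over a domain containing $\{|y|\le e^{\ga s}/2\}$. Its slopes are at most $1/10$, and $R\ge\ep\la r_*/4$.
\item[(B2)] $\ep\la|\bh|+(\ep\la)^2|\nab\bh|\le C_2Y^{-1/4}$ on $\Sigma_t$.
\item[(B3)] $\|\phi^0\|_m\le e^{-8M\rho\ka}$ and $\|\phi^{\ne}\|_m\le e^{-\ga s}$.
\end{enumerate}
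These hold initially with room to spare. In the variables of the $n$-th step, \eqref{force} has frequencies at most $5M\ka$. It decays rapidly for $|y|\gg\ka$. So (B3) gives $|\Phi|_\rho\lesssim\ka^Ce^{-3M\rho\ka}$, and Proposition~\ref{p:sym} applies. It follows that
\begin{equation}\label{rates}
\ep=(1+o(1))\ep_n,\quad\frac{\la_s}\la=-1+o(1),\quad\frac{\ep_s}\ep=o(1),\quad\ka^2\lesssim s,\quad|\mathfrak a|\lesssim\ka^Ce^{-\ga s}.
\end{equation}
The bound $\ka^2\lesssim s$ is essential, as it makes $e^{-\ga s}$ much smaller than $e^{-C\ka}$. By Sobolev embedding,
\begin{equation}\label{near}
U=U^a+O(e^{-\ka})\quad\text{in }C^8,\ \text{in the variables \eqref{scale}, for }Y\le e^{\sqrt\ka}.
\end{equation}

\subsection{Bounds for the curvature}
In this subsection we measure all geometric quantities in the unit of length $\ep\la$.

\begin{prop}\label{p:en}
Under (B1)--(B3) we have
\begin{equation}\label{curv}
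|\nab^j\bh|\lesssim\ka^CY^{-1/5}\quad(j\le N_1),\qquad|\bh|+|\nab\bh|\lesssim\ka^CY^{-1/4-c}.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: Lower order terms.} By (B1) and the conservation of volume, $\{Y\le Y_0\}$ has volume at most $\ka^CY_0^{C/\ga}$. So (B2) bounds $\bh$ and $\nab\bh$ by $\ka^C$ in $L^p$ for all $p\ge N_0-1$, provided $N_0$ is large. Hamilton's inequalities \cite[\S12]{Ha} state that on a closed manifold, with constants independent of the metric,
\[
\|\nab^iT\|_{L^{p_i}}\lesssim\|\nab^nT\|_{L^2}^{i/n}\|T\|_{L^p}^{1-i/n},\qquad\frac1{p_i}=\frac i{2n}+\Big(1-\frac in\Big)\frac1p,\quad p\ge2 .
\]
Let $N_0\le N\le N_3$ be even. We call \emph{negligible} the integral of a product of $n\ge4$ factors $\nab^{j_i}\bh$, where $j_i\le N$, at most one $j_i$ equals $N$, and $\sum(j_i+1)$ is $2N+2$ or $2N+4$. For such a product, $\tau=\sum(j_i-1)_+/(N-1)$ satisfies
\[
2-\frac{2(n-2)}{N-1}\le\tau\le2-\frac1{N-1}.
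\]
Apply H\"older's inequality and Hamilton's inequalities for $T=\nab\bh$, with the exponent $p=(n-\tau)/(1-\tau/2)\ge N-1$. This bounds every negligible term by $\ka^C(1+\|\nab^N\bh\|_{L^2})^{2-c}$.

\emph{Step 2: The modified energy.} Put $\mathbf f=\Delta^{N/2-1}\bH$ and $S_{ij}=\langle J\bH,\bh_{ij}\rangle=-\frac12\pa_tg_{ij}$, where $g$ now denotes the full induced metric. By \eqref{jacobi}, $D_t\bH=J\Delta\bH+S^{ij}\bh_{ij}$. We commute this with $\Delta^{N/2}$. The curvature of the normal bundle in the directions $(t,i)$ is $\pm\langle\bh_i^j,\nab_j\bH\rangle J$, and Simons' identity gives $\Delta^{N/2}\bh=\nab^2\mathbf f$ up to cubic terms. Up to terms which are negligible when paired with $\Delta\mathbf f$, we obtain
\begin{align*}
D_t\Delta\mathbf f={}&J\Delta^2\mathbf f+(N+1)S^{ij}\nab_{ij}^2\mathbf f\pm\langle\bh^{ij},\nab^2_{ij}\mathbf f\rangle J\bH\\
&+\langle\nab^2_{ij}\mathbf f,J\bH\rangle\bh^{ij}+\langle\bh^{ij},J\Delta\mathbf f\rangle\bh_{ij}.
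\end{align*}
In complex notation, with $J=i$, the right hand side is
\[
i\Delta^2\mathbf f+(c_NS^{jl}+i\mathsf b^{jl})\nab^2_{jl}\mathbf f+\mathsf c^{jl}\,\overline{\nab^2_{jl}\mathbf f},\qquad N\le c_N\le N+2 .
\]
Here $\mathsf b,\mathsf c$ are symmetric and quadratic in $\bh$, and $\mathsf b$ is real. Pair this with $\Delta\mathbf f$ and integrate by parts twice. The contribution of $\mathsf b$ is negligible. The contribution of $\mathsf c$ is cancelled by the time derivative of $\re\int i\mathsf c^{jl}\,\overline{\nab_j\mathbf f}\ \overline{\nab_l\mathbf f}$. This correction, and all other terms in its derivative, are negligible.

Let $E_N$ be $\|\Delta\mathbf f\|_{L^2}^2$ plus the correction. It differs by negligible terms from both $\|\nab^N\bh\|_{L^2}^2$ and $\|\nab^2\mathbf f\|_{L^2}^2$. Taking into account that our unit of length is changing, we get
\begin{equation}\label{EN}
\frac{dE_N}{ds}\le-\big(2N+2-d-o(1)\big)E_N+2c_N\int\ka S^{jl}\langle\nab_j\nab\mathbf f,\nab_l\nab\mathbf f\rangle+\ka^C .
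\end{equation}
Initially $E_N\lesssim\ka^C$, as $\la_0$ is small.

\emph{Step 3: The top energy.} For $Y\ge\ka^4$, (B2) gives $\ka S=o(1)$. For $Y\le\ka^4$ we may compute $\ka S$ on $U^a$, by \eqref{near}. There it is $O(\jy^{-1/2})$ by \eqref{coef}, and it is locally $o(1)$ close to its value on $U_*$. On $U_*$ it is $O(1/k)$ in the $y$ directions, and at most $r_*^{-2}\le1$ in the unit angular direction $\hat\theta$. Thus $\ka S\le(1+o(1))g$, and \eqref{EN} yields
\[
E_{N_3}\lesssim e^{(d+3)s}.
\]
The exponent does not depend on $N_3$.

\emph{Step 4: The intermediate energies.} Let $N\le N_2$. By Step 3, the integral in \eqref{EN} is at most
\[
\frac1{10}\|\nab^2\mathbf f\|_{L^2}^2+2\int_{Y\le\ka^4}|\nab_{\hat\theta}\nab\mathbf f|^2 .
\]
By (B2) and Moser's estimates, on unit balls the $H^{N_3}$ norm of $\pa^2U$ is $O(1+\|\nab^{N_3}\bh\|_{L^2})$. We interpolate this with (B2) and (B3). Since $N_3\gg N_2$, on $Y\le\ka^4$ the $C^{N_2+3}$ norm of $U-\bar U$ is $O(e^{-\ga s/2})$. The same norm of $\pa U$ grows at most at an arbitrarily small exponential rate.

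For a symmetric tube, $\nab_{\hat\theta}\nab\mathbf f$ consists only of connection terms. Hence $|\nab_{\hat\theta}\nab\mathbf f|\lesssim1+|\nab\mathbf f|$ on $Y\le\ka^4$. By H\"older's and Hamilton's inequalities, the last integral is at most $\ka^C(1+|E_N|)^{1-c}$. Now \eqref{EN} gives $\frac d{ds}E_N\le-E_N+\ka^C$. Interpolating for odd $N$, we conclude that
\begin{equation}\label{mid}
\|\nab^N\bh\|_{L^2}\lesssim\ka^C,\qquad N_0\le N\le N_2 .
\end{equation}
Interpolation with (B2) on unit balls gives the first bound in \eqref{curv}.

\emph{Step 5: Improved decay.} Along normal trajectories, (B2) and \eqref{rates} give
\begin{equation}\label{Yrate}
\pa_s\log Y=1+o(1)+O(Y^{-1}).
\end{equation}
Take $N=3N_0$ and pair \eqref{evol} with $Y^{3/4}\nab^N\bh$. In each cubic term, one factor is bounded in $L^2$ by \eqref{mid}, and the product of the other two is $O(\ka^CY^{-2/5})$. The commutator with the weight is bounded by \eqref{mid}. The gain from the changing unit of length dominates the growth \eqref{Yrate} of the weight. Hence $\|Y^{3/8}\nab^N\bh\|_{L^2}\lesssim\ka^C$, and by interpolation $|\nab^N\bh|\lesssim\ka^CY^{-1/3}$.

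Now interpolate with (B2) along geodesic segments of length $Y^{1/(12N)}$. This gives $|\nab\bh|\lesssim\ka^CY^{-1/4-c}$, and then the same bound for $\nab^2\bh$. Finally, \eqref{evol} for $N=0$ yields
\[
\pa_s|\bh|\le-(1-o(1))|\bh|+\ka^CY^{-1/4-c}.
\]
In view of \eqref{Yrate}, integration gives the bound for $\bh$.
\end{proof}

\section{The proof of the main theorem}\label{s:end}

In this last section we improve the bootstrap assumptions, and read off the asymptotics.

\subsection{The geometric bounds}
For $Y\le e^{\sqrt\ka}$, both (B1) and (B2) are improved by \eqref{near}, \eqref{coef} and Proposition~\ref{p:sym}a), if $C_2$ is large. For larger $Y$, (B2) is improved by \eqref{curv}.

Consider a point with $e^{\sqrt\ka}\le Y\le e^{\ga s}$. Follow its trajectory back to the last time $s_1$ at which $Y=e^{\sqrt\ka}$, or to $s_1=s_0$ if there is none. At time $s_1$ the point lies on a tube close to $U^a$. By (B2) and \eqref{Yrate}, since then it has moved by $O(\la(s_1))$, and its tangent plane has turned by $o(1)$. By \eqref{rates}, the frame has turned by $o(\ep(s_1))$ and has moved by $O(\la(s_1))$. The resulting displacements are small compared with $R$. So the slopes are still at most $3k^{-1/2}$, and $R\ge\ep\la r_*/2$.

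By \eqref{Yrate}, no trajectory enters $\{Y\le e^{\ga s}\}$. The projection to $(x,\theta)$ therefore remains a covering of degree one. This improves (B1).

\subsection{The hypotheses of the linear theory}
By (B1) and \eqref{curv}, the norms $\|\phi^0\|_{N_1}$ and $\|\phi^{\ne}\|_{N_1}$ are $O(\ka^C)$. By interpolation, \eqref{near} holds with $3N_1/4$ derivatives. The first two time derivatives of $\bar U$ are given by \eqref{graph}, up to terms containing $\mathfrak a$ and $\mathfrak a_s$, both of which are $O(\ka^Ce^{-\ga s})$.

For each tube $U_A$, the aspect ratio $\ep$ in \eqref{par} is constant, and the minimum of $R$ moves along the axis, which is a normal trajectory. Hence Proposition~\ref{p:sym}b) gives $\ep_s=O(\ep^3)$ and $b_0,\pa_sb_0=O(\ep^2)$. For $Y\le e^{\sqrt\ka}$, the remaining parts of (L1)--(L3) follow from \eqref{coef} and Proposition~\ref{p:sym}a). Here $\dot r$ vanishes to second order at $y=0$ by the choice of parameters.

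For $e^{\sqrt\ka}\le Y\le e^{\ga s/2}$ we use \eqref{curv}. In the variables \eqref{scale}, it bounds $\bar U_\si$, $\nab^2\bar U$ and their derivatives by $Y^{-1/6}$. Also $1\lesssim r/r_*\lesssim\ka$ and $|\nab r|\lesssim\ka$. So (L1) and (L2) hold there too.

We extend the coefficients to $\R^k$ by replacing them with
\[
\chi g+(1-\chi)I,\qquad r^\chi r_*^{1-\chi},\qquad\chi a,\quad\chi a_0,\quad\chi\mathbf c,\qquad\chi b-(1-\chi)\frac{\la_s}\la y .
\]
Since $\dot\chi$ and $\jy\nab\chi$ are $O(1/s)$, and $\ka^2\lesssim s$, the hypotheses are preserved. Thus Proposition~\ref{p:lin} applies.

\subsection{The nonlinear terms}
We measure variations in the unit $\la$. Let $|u|_j$ be the pointwise sum of the derivatives which appear in $\|\cdot\|_j$. Let $u$ be $U-\bar U$ or $U^a-\bar U$, and let $\phi$ be $\phi^{\ne}$ or $\phi^0$ accordingly. In the quadratic Taylor remainder of \eqref{graph}, each term contains a second derivative of a tube, or a factor $R^{-1}$. By \eqref{curv} and \eqref{coef}, where $\chi=1$ this remainder is bounded by
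\[
\ka^C|u|_2\min\big(|u|_2,Y^{-1/5}\big)\lesssim\ka^C|u|_2\min\big(Y^{4m}\|\phi\|_m,Y^{-1/5}\big)\lesssim\ka^C|u|_2\|\phi\|_m^c .
\]

The motion of the frame contributes a Killing field, evaluated on $U$ rather than on $\bar U$. The difference is $O(\ka^C|\mathfrak a|Y|U-\bar U|_1)$. Since also $|U-\bar U|_1\lesssim Y$, its norm $\|\cdot\|_0$ is $O(\ka^C|\mathfrak a|\|\phi^{\ne}\|_m^{1/2})$.

The error $E$ is the average in $\theta$ of these two contributions for $u=U-\bar U$. So its norm is $O(e^{-(1+c)\ga s})$. As above, where $\chi=1$ it also satisfies the pointwise bound $|E|_1\lesssim e^{-cs}$, which controls the term bilinear in $E$ and $u$.

All terms supported in $Y\ge e^{\ga s/4}$ are $O(\ka^CY^3)$. These include the commutators with $\chi$ and the errors from the extension of the coefficients. Since $m\gg k$, their norm is $O(e^{-2\ga s})$.

Each of the above terms is $O(\ka^C)$ in $\|\cdot\|_{N_1-4}$. As $N_1$ is large, interpolation gives the same bounds in $\|\cdot\|_{j_0}$, with smaller exponents $c$. Thus $\phi^{\ne}$ solves the linear equation of Proposition~\ref{p:lin} with a source of size $e^{-(1+c)\ga s}$. By subtracting a Killing field, we may assume that this source satisfies \eqref{orth}. If $\Sigma_0$ is close enough to $\Sigma'$, Duhamel's formula gives
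\[
\|\phi^{\ne}\|_m\lesssim\ka^Ce^{-(1+c)\ga s}\ll e^{-\ga s}.
\]

The equation for $\phi^0$ contains $E$ and two further terms. The first is the truncation error $(1-P)\NN_\ep(U^a)$. By \eqref{tail} with $a=0.95\rho$, its norm is $O(e^{-9M\rho\ka})$. The second comes from \eqref{force}, and equals $-\DD\phi^0$ up to an error. The symbol of $\DD$ is supported in $\ep|y|\le2$, $\ep|\eta|\le2M$, and it has $N_1/2$ derivatives in $y$ under control, as does $\MM$. So this error is at most $\ep^{N_1/4}\|\phi^0\|_m$ in $\|\cdot\|_{j_0}$. Since $\ka_s=O(\ep)$, Duhamel's formula gives
\[
\|\phi^0\|_m\lesssim\ka^C\big(e^{-9M\rho\ka}+e^{-8(1+c)M\rho\ka}+e^{-cs}\big)+\ep\, e^{-8M\rho\ka}\ll e^{-8M\rho\ka}.
\]
For the last term we used that the exponent in Proposition~\ref{p:lin} does not depend on $N_1$. This improves (B3).

\subsection{The blow-up}
By continuity, (B1)--(B3) hold, and the solution is smooth, on $[0,T)$ with $T=\lim t_n$. By Proposition~\ref{p:sym}c), $T$ is finite and $T-t_n\sim\frac12\ep_n\la_n^2$. Moreover $X_n$ converges, with error $o(\la_n)$, and $A_n$ converges to a rotation of $A_*$. By \eqref{rates} the moving frame converges as well, and near the neck it differs from its limit by $o(\ep\la)$.

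Use the limiting frame, translated to $\lim X_n$ and rotated so that $\lim A_n=A_*$. By \eqref{near}, Proposition~\ref{p:sym}b) and analytic continuation, the rescaled solution on the $n$-th step converges to $U_*$ locally in $C^2$. Finally,
\[
\ep_n^{-2}\sim2c_d|\log\la_n|\sim c_d|\log(T-t_n)|,
\]
and $c_d=2/d+O(d^{-2})$ by \eqref{qi}. This proves part b) of Theorem~\ref{main}.

With $\ep,\la$ as in the theorem, $\ep\la|\bh|$ converges to $1/r_*$ on bounded sets of $y$. By (B2) it is small where $Y$ is large. Hence $\ep\la\sup|\bh|\to1$. In particular $T$ is the maximal time of existence, and part a) follows. \qed

\end{document}
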